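\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Large deviations for linear spectral statistics of dense inhomogeneous random graphs with graphon limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

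\begin{document}

\begin{abstract}
We compute the exponential moments at speed $n^2$ of linear spectral statistics of dense inhomogeneous random graphs, for all test functions in a fixed ball of a $C^6$-type norm. The limit is a variational problem over graphons in which relative entropy competes with the free energy of a spherical matrix model. This gives matching upper and lower large deviation bounds for the empirical spectral distribution near its typical value. For $G(n,p)$, and in particular for symmetric random sign matrices, the rate is explicit in a smooth neighborhood of the semicircle law: it combines a Bernoulli relative entropy with Voiculescu's free entropy. The explicit formula fails for large test functions, and the global large deviation principle remains open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Graph limits and the global spectrum}
Let $A_n$ be the adjacency matrix of a random graph whose edges appear independently with probabilities $p_{ij}$ of order one, and let $\mu_n$ be the empirical spectral distribution (ESD) of $A_n/\sqrt n$. Suppose that $(p_{ij})$ converges to a graphon $W$. Then $\mu_n$ has a limit $\mu_W$, determined by the tree densities of $W(1-W)$ \cite{Zhu}. X.~Zhu and Y.~Zhu \cite{ZZ} studied the next order. They proved that polynomial linear spectral statistics are asymptotically Gaussian, and expressed the covariance through homomorphism densities.

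These results describe typical graphs. The remaining question about the global spectrum concerns atypical ones. What is the probability that $\mu_n$ is close to a measure other than $\mu_W$, and how does $W$ determine it?

\subsection{Large deviations of the spectral distribution}
For the Gaussian orthogonal ensemble (GOE), Ben Arous and Guionnet \cite{BAG} proved a large deviation principle (LDP) at speed $n^2$. Their proof uses the joint density of the eigenvalues, and their rate function involves the free entropy of Voiculescu \cite{Voi}. Without such a density, LDPs are known in models where a cheaper mechanism dominates. These include entries with tails heavier than Gaussian \cite{BC1}, graphs of bounded average degree \cite{BC2}, and sparse graphs with $\log n\ll np\ll n$ \cite{Aug}. In the last case Augeri showed that deviations come from a change of the underlying graphon. For Gaussian matrices with a variance profile, an upper bound is given in \cite{Gui02}.

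For dense graphs, and for Wigner matrices with bounded entries in general, the problem is a long-standing open one; see \cite{Gui22,Aug}. Concentration inequalities identify the speed $n^2$ \cite{GZ} but not the rate. The LDP for graphons \cite{CV} sees only eigenvalues of order $n$, and the LDP of \cite{GH} concerns the top eigenvalue. The difficulty is that a change of graphon and a collective displacement of the eigenvalues have costs of the same order.

\subsection{Contribution of this paper}
We solve the problem for dense graphs in a neighborhood of the typical spectrum whose size does not depend on $n$. To our knowledge these are the first sharp rates in this range, even for $G(n,1/2)$. Table~\ref{tab} places them among the earlier results.

\begin{table}[h]
\small\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}\hline
Model & Speed & Source of the rate & Range & Reference\\\hline
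GOE & $n^2$ & free entropy & global & \cite{BAG}\\\hline
$G(n,p)$, $\log n\ll np\ll n$ & $n^2p$ & graphon entropy & global & \cite{Aug}\\\hline
Dense, graphon limit & $n^2$ & graphon entropy, spherical model & local & Theorems \ref{thm:F}, \ref{thm:LD}\\\hline
$G(n,p)$, $p$ fixed & $n^2$ & Bernoulli entropy, free entropy & local & Theorems \ref{thm:ERF}, \ref{thm:ER}\\\hline
\end{tabular}
\vspace{0.1in}
\caption{Large deviations of the ESD.}\label{tab}
\end{table}

\subsubsection{A graphon variational formula}
We show that $n^{-2}\log\E\exp(n\tr V(A_n/\sqrt n))$ converges for small $V$, and we identify the limit. The graph chooses a new graphon $q$, pays its relative entropy with respect to $W$, and then behaves like a spherical matrix with variance profile $q(1-q)$.

\subsubsection{Free entropy counts graphs}
For $G(n,p)$ the spherical model is solvable. In particular, let $\mu$ be a centered measure of variance $1/4$ that is a small smooth perturbation of the semicircle law $\sigma_{1/4}$ of that variance. Then the number of graphs on $[n]$ with ESD close to $\mu$ is
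\[
2^{\binom n2}\exp\Big(\frac{n^2}2\iint\log|x-y|\,\big(d\mu(x)d\mu(y)-d\sigma_{1/4}(x)d\sigma_{1/4}(y)\big)+o(n^2)\Big).
\]

\subsubsection{A replacement principle at the exponential scale}
Under the tilted measure the entries are dependent, and the field acting on one entry is of order one. Every moment of the entry therefore matters in a Lindeberg replacement. We show that this field is a bilinear form in two almost independent rows, and hence Gaussian. So the tilt changes the law of an entry only by a factor $e^{\alpha x+\theta x^2/2}$. Two Lagrange multipliers cancel this factor, after which Bernoulli entries can be deformed into Gaussian ones at no cost.

Several ideas come from earlier work. The expectation that Ising and spherical models agree at high temperature goes back to the physics of glasses without disorder \cite{MPR,CKPR}; see \cite{BS} for a rigorous result on orthogonal spin glasses. Lemma~\ref{lem:cube} is due to Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV}, and we give a short proof by the Bochner method of \cite{BCDP}. Lemma~\ref{lem:bil} is a variant of a theorem of Jiang, Lee and Vempala \cite{JLV} on inner products of log-concave vectors. The use of Langevin dynamics for convex matrix models follows \cite{GS}. The transport inequality in Section~\ref{sec:ER} is of the kind found in \cite{LP}.

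\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains definitions, and Section~\ref{sec:main} states the results. Section~\ref{sec:edge} finds the law of one entry under a tilted measure. Sections~\ref{sec:inh} and~\ref{sec:ER} prove the theorems for inhomogeneous and Erd\H{o}s--R\'enyi graphs, respectively. Four auxiliary lemmas are proved in Appendix~\ref{app}.

\subsubsection*{Notation}
We write $\mu(f)=\int f\,d\mu$, and $d_{BL}$ for the bounded Lipschitz distance. Relative entropy is denoted by $\KL$, and $\KL(q\|p)$ refers to two Bernoulli laws. The Euclidean, operator and Frobenius norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$. For a pair $e=\{i,j\}$, the matrix $E_e$ has ones at $(i,j)$ and $(j,i)$ and zeros elsewhere. The symbols $O_P$ and $o_P$ denote bounds in probability.

\section{Graphons, test functions and spherical models}\label{sec:prelim}

Here a \emph{graphon} is a symmetric measurable function $W:[0,1]^2\to[0,1]$. The distance $\delta_1(W,W')$ is the infimum of $\|W^\phi-W'\|_1$ over measure-preserving bijections $\phi$ of $[0,1]$. We identify a symmetric $k\times k$ matrix $q$ with a step function on the uniform partition of $[0,1]^2$.

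Given $k$, split $[n]$ into $k$ consecutive \emph{blocks} whose sizes differ by at most one. An \emph{edge class} is the set of pairs joining two given blocks, which may coincide. The matrix $q$ then defines numbers $q_e$ that are constant on edge classes.

\begin{definition}[Norm of a test function]
For $V:\R\to\R$, let $\|V\|_*$ be the infimum of $\int(1+|\im z|^{-4})\,|\rho|(dz)$ over compactly supported real signed measures $\rho$ on $\mathbb C$, of total mass zero, such that
\[
V(x)=\int\log|z-x|\,\rho(dz).
\]
We call $V$ \emph{elementary of weight $\eps$} if such a $\rho$ can be chosen finitely supported in the open upper half-plane, with the above integral equal to $\eps$.
\end{definition}

\begin{lemma}\label{lem:test}
If $V\in C^6$ is supported in $[-L,L]$, then $\|V\|_*\le C_L\|V\|_{C^6}$. Any $V$ with $\|V\|_*<\eps$ is a uniform limit of elementary functions of weight less than $\eps$. An elementary function of weight $\eps$ is bounded, has bounded variation, and satisfies $\|V'\|_\infty,\|V''\|_\infty\le\eps$.
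\end{lemma}

\begin{proof}
We use a Helffer--Sj\"ostrand type extension. Let $\chi$ be a smooth cutoff equal to $1$ near $0$, and put
\[
\widetilde V(x+iy)=\chi(y)\Big(V(x)-\tfrac{y^2}{2}V''(x)+\tfrac{y^4}{24}V^{(4)}(x)\Big).
\]
Then $|\Delta\widetilde V|\le Cy^4\|V\|_{C^6}$, and Green's formula gives the representation with $\rho=\Delta\widetilde V/2\pi$.

For the second claim, reflect $\rho$ into the upper half-plane and write $V=\int(\log|z-\cdot|-\log|i-\cdot|)\rho(dz)$. On the support of $\rho$, the integrand is a continuous function of $z\notin\R$ with values in $C_b(\R)$, of norm $O(1+|\log\im z|)$. Discard a thin strip near $\R$ and take Riemann sums. The extra atom at $i$ has arbitrarily small mass. The last claim follows by differentiation, since total mass zero gives $V'(x)=O(x^{-2})$.
\end{proof}

\begin{definition}[Spherical model]
Let $s$ be a symmetric $k\times k$ matrix with positive entries. Let $X^s$ be uniformly distributed on the set of real symmetric $n\times n$ matrices with zero diagonal whose entries have, on every edge class, average $0$ and average square $s_e$. This set is a product of spheres. Put
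\[
\mathcal G_n(V,s)=\frac1{n^2}\log\E\exp\big(n\tr V(X^s/\sqrt n)\big).
\]
\end{definition}

\begin{definition}[Free entropy]
Let $\mathcal P_s$ be the set of probability measures on $\R$ with mean $0$ and variance $s>0$. For $\mu\in\mathcal P_s$ put
\[
\Sigma(\mu)=\iint\log|x-y|\,d\mu(x)d\mu(y),\qquad I_0(\mu)=-\frac12\Sigma(\mu)+\frac14\log s-\frac18 .
\]
The functional $I_0$ is nonnegative and invariant under dilations. It vanishes exactly at semicircle laws. We write $\sigma$ for the semicircle law on $[-2,2]$.
\end{definition}

\section{Main results}\label{sec:main}

\begin{assumption}[Dense graphs with a graphon limit]\label{ass}
The matrix $A_n$ is symmetric with zero diagonal. Its entries above the diagonal are independent $\mathrm{Ber}(p_{ij})$ variables, with $c\le p_{ij}\le1-c$ for a constant $c>0$. The step graphon $W_n$ of $(p_{ij})$ satisfies $\delta_1(W_n,W)\to0$.
\end{assumption}

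This is the mode of convergence used for the dense regime in \cite{ZZ}.

\subsection{Inhomogeneous random graphs}

\begin{theorem}[Exponential moments]\label{thm:F}
There is an absolute constant $\eps_0>0$ such that the following holds whenever $\|V\|_*<\eps_0$.
\begin{enumerate}
\item The limit $\mathcal G(V,s)=\lim_n\mathcal G_n(V,s)$ exists for every $k$ and every $s$ with entries in $(0,1/4]$.
\item Under Assumption~\ref{ass}, $n^{-2}\log\E\exp(n\tr V(A_n/\sqrt n))$ converges to
\begin{equation}\label{eq:F}
\mathcal F_W(V)=\sup_{q}\Big\{\mathcal G\big(V,q(1-q)\big)-\frac12\int_{[0,1]^2}\KL\big(q(x,y)\,\|\,W(x,y)\big)\,dx\,dy\Big\}.
\end{equation}
The supremum is over symmetric matrices $q$ of all sizes with entries in $(0,1)$, and $q(1-q)$ is taken entrywise. If $W$ is a $k\times k$ step function, size $k$ suffices.
\end{enumerate}
\end{theorem}

\begin{theorem}[Large deviations]\label{thm:LD}
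Let Assumption~\ref{ass} hold.
\begin{enumerate}
\item If $\|V\|_*<\eps_0$, there is a probability measure $\mu_{W,V}$ such that $\frac d{d\beta}\mathcal F_W(V+\beta f)|_{\beta=0}=\mu_{W,V}(f)$ for all $f\in C_c^6$. Moreover,
\[
\lim_{\delta\to0}\ \lim_{n\to\infty}\frac1{n^2}\log\PP\big(d_{BL}(\mu_n,\mu_{W,V})<\delta\big)=\mathcal F_W(V)-\mu_{W,V}(V),
\]
where the inner limit may be taken as either $\liminf$ or $\limsup$.
\item Let $0\ne f\in C_c^6$ and $\beta_0=\eps_0/\|f\|_*$. Then $\Lambda(\beta)=\mathcal F_W(\beta f)$ is $C^1$ on $(-\beta_0,\beta_0)$. For $\Lambda'(0)<x<\Lambda'(\beta_0-)$,
\[
\lim_{n\to\infty}\frac1{n^2}\log\PP\big(\tr f(A_n/\sqrt n)\ge nx\big)=-\sup_{0\le\beta<\beta_0}\{\beta x-\Lambda(\beta)\}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Nondegeneracy]
The interval in part (2) is nonempty if, for instance, $W\le\frac12-c$ and $\int xf'\,d\mu_W\neq0$. Indeed, choose $U$ near $W$ with $U(1-U)=(1+\delta)W(1-W)$, so that $\mu_U$ is a dilation of $\mu_W$. A change of measure gives $\Lambda(\beta)\ge\beta\mu_U(f)-C\delta^2$. Optimizing over $\delta$ gives $\Lambda(\beta)\ge\beta\Lambda'(0)+c'\beta^2$ for small $\beta$.
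\end{remark}

\subsection{Erd\H{o}s--R\'enyi graphs}
In this subsection $A_n$ is the adjacency matrix of $G(n,p)$ with $p\in(0,1)$ fixed.

\begin{theorem}[Exponential moments for $G(n,p)$]\label{thm:ERF}
If $\|V\|_*<\eps_0$, then
\begin{equation}\label{eq:ERF}
\lim_{n\to\infty}\frac1{n^2}\log\E e^{n\tr V(A_n/\sqrt n)}=\sup_{0<q<1}\ \sup_{\mu\in\mathcal P_{q(1-q)}}\Big\{\mu(V)-I_0(\mu)-\frac12\KL(q\|p)\Big\}.
\end{equation}
\end{theorem}

\begin{theorem}[Rate function for $G(n,p)$]\label{thm:ER}
There is $\delta_p>0$ with the following property. Let $|q-p|\le\delta_p$, with $q=1/2$ if $p=1/2$. Let $\mu\in\mathcal P_{q(1-q)}$ be the image, under an increasing affine map, of a probability measure $(1+\varphi)\,d\sigma$ with $\|\varphi\|_{C^6[-2,2]}\le\delta_p$. Then, with either $\liminf$ or $\limsup$ as the inner limit,
\[
\lim_{\delta\to0}\ \lim_{n\to\infty}\frac1{n^2}\log\PP\big(d_{BL}(\mu_n,\mu)<\delta\big)=-I_0(\mu)-\frac12\KL(q\|p).
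\]
\end{theorem}

\begin{remark}[Sign matrices]
Take $p=1/2$. Up to a rank-one matrix and the identity, $2A_n$ is a symmetric matrix of independent signs. So for centered measures of variance $1$ that are smoothly close to $\sigma$, sign matrices have the same rate as the GOE.
\end{remark}

\begin{remark}[Some smallness is necessary]
Take $p=1/2$ and $V=\beta V_0$, where $V_0\in C_c^6$ takes values in $[0,1]$ and equals $1$ only at $\pm1/2$. The ESDs of Paley graphs converge to $\frac12(\delta_{-1/2}+\delta_{1/2})$. Along their orders, the left side of \eqref{eq:ERF} is therefore at least $\beta-\frac12\log2$. The right side minus $\beta$ tends to $-\infty$ as $\beta\to\infty$, because $I_0$ blows up near atomic measures. Thus \eqref{eq:ERF} is false for large $V$. We do not determine the rate in that range.
\end{remark}

\section{The law of one entry under a tilted measure}\label{sec:edge}

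In this section $V=\sum_{r=1}^mc_r\log|z_r-\cdot|$ is elementary of weight $\eps<\eps_0$, and $n$ is large. For a real symmetric matrix $X$ of size at most $n$, put $\Phi(X)=n\tr V(X/\sqrt n)$. The Hoffman--Wielandt and interlacing inequalities give
\begin{equation}\label{eq:crude}
|\Phi|\le Cn^2,\qquad|\Phi(X)-\Phi(X')|\le Cn\min\{\|X-X'\|_F,\ \mathrm{rank}(X-X')\}.
\end{equation}
Deleting a row and the corresponding column changes $\Phi$ by at most $Cn$. We write $\Phi^i$, $\Phi^j$ and $\Phi^{ij}$ for $\Phi$ evaluated after deleting the indicated indices.

Fix a symmetric $k\times k$ matrix $q$ with entries in $(0,1)$, and put $s=q(1-q)$. Under a reference measure $\PP_0$, let $\xi_e\sim\mathrm{Ber}(q_e)$ and $g_e\sim N(0,1)$ be independent, and write $\zeta_e=(\xi_e,g_e)$. For $t\in[0,\pi/2]$ let $X$ have zero diagonal and entries
\[
X_e=\cos t\,(\xi_e-q_e)+\sin t\,\sqrt{s_e}\,g_e .
\]
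Given symmetric $k\times k$ matrices $\lambda$ and $\omega$, define probability measures
\[
\nu_e(d\zeta_e)\propto e^{\lambda_eX_e-\omega_eX_e^2/2}\,\PP_0(d\zeta_e),\qquad \pi\propto e^{\Phi(X)}\prod_e\nu_e .
\]
The measure $\pi$ is invariant under permutations within blocks, a property we call \emph{exchangeability}. Constants $C$ may depend on $V$, $k$, $q$ and a bound for $\lambda$. The constants $C_0$, $\eps_0$, $\eps_1$ and $\omega_0$ are absolute.

\subsection{Concentration}
The next three lemmas are proved in Appendix~\ref{app}. On a discrete cube, $\partial_\alpha$ denotes the difference in coordinate $\alpha$.

\begin{lemma}\label{lem:cube}
There is $\eps_1\in(0,1)$ with the following property. Let $\Psi:\{0,1\}^N\to\R$, and suppose that the matrix $J=(\partial_\alpha\partial_\beta\Psi)$, with zero diagonal, satisfies $\|J\|\le\eps_1$ at every point. Then the probability measure proportional to $e^\Psi$ satisfies $\Var f\le\frac12\sum_\alpha\E(\partial_\alpha f)^2$.
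\end{lemma}

\begin{lemma}\label{lem:hess}
Let $X$ be any real symmetric matrix of size at most $n$. Let $Y_\alpha=h_\alpha E_{e_\alpha}$ be a finite family with $|h_\alpha|\le1$, in which the pairs $e_\alpha$ may repeat. Put
\[
J_{\alpha\beta}=\Phi(X+Y_\alpha+Y_\beta)-\Phi(X+Y_\alpha)-\Phi(X+Y_\beta)+\Phi(X).
\]
Then, for $n\ge n_0(V)$ and all real vectors $u,v$,
\[
\Big|\sum_{\alpha,\beta}u_\alpha v_\beta J_{\alpha\beta}\Big|\le C_0\eps\,[u]\,[v],\qquad\text{where }\ [u]^2=\sum_e\Big(\sum_{\alpha:\,e_\alpha=e}|u_\alpha h_\alpha|\Big)^2.
\]
\end{lemma}

\begin{lemma}\label{lem:bil}
Let $x,y$ be independent centered random vectors of dimension at most $n$. Suppose that each satisfies
\begin{equation}\label{eq:P'}
\E|f(x)-\E f(x)|^2\le C\sum_l\E\sup_{|u|\le1}|\partial_lf(x+u\mathbf e_l)|^2
\end{equation}
for smooth vector-valued $f$ with polynomially bounded derivatives. Let $M$ be a real matrix with $\|M\|\le C$, and put $Y=x^TMy/\sqrt n$. Then $\E e^{iY}=e^{-\Var(Y)/2}+O(n^{-1/2})$.
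\end{lemma}

Put $\omega_0=\eps_1/2$, and assume from now on that all entries of $\omega$ satisfy $|\omega_e|\le\omega_0$. For a function $f$ of the $\zeta_e$, let
\[
|\D f|^2=\sum_e\big(|\partial_{\xi_e}f|^2+|\partial_{g_e}f|^2\big),
\]
where $\partial_{\xi_e}$ is a difference and $\partial_{g_e}$ is a derivative. We claim that if $6C_0\eps_0\le\omega_0$, then
\begin{equation}\label{eq:P}
\Var f\le2\,\E|\D f|^2
\end{equation}
for $f$ smooth in $g$ with polynomially bounded derivatives. This holds under $\pi$, and under $\pi$ conditioned on any set of the $\zeta_e$. It also holds if $\Phi$ is replaced by $\tau\Phi+(1-\tau)(\Phi^i+\Phi^j-\Phi^{ij})$ with $\tau\in[0,1]$.

To see this, replace each $g_e$ by a normalized sum of $K$ independent signs. The increments $h_\alpha$ of $X_e$ then satisfy $\sum_{\alpha:e_\alpha=e}h_\alpha^2=\cos^2t+4s_e\sin^2t\le1$, so $[u]\le|u|$. By Lemma~\ref{lem:hess}, the $\Phi$ terms contribute at most $6C_0\eps$ to $\|J\|$, allowing for the removal of the diagonal. The $\omega$ term contributes at most $\omega_0$, and linear terms contribute nothing. Apply Lemma~\ref{lem:cube} and let $K\to\infty$ with $n$ fixed. The weights are uniformly integrable because the signs are sub-Gaussian and $|\omega_e|s_e\le1/8$. This proves \eqref{eq:P}.

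The density of $\pi$ with respect to $\prod\nu_e$ is at most $e^{Cn^2}$, so $\E_\pi\sum_eg_e^2\le Cn^2$. Exchangeability and \eqref{eq:P} now give
\begin{equation}\label{eq:mom}
\E_\pi g_e^4\le C.
\end{equation}

\subsection{The tilt is quadratic}

\begin{prop}\label{prop:edge}
The following holds if $\eps_0$ is small enough. Fix $t\in(0,\pi/2]$ and an edge class. Suppose that, along a subsequence, $(\lambda,\omega)$ converges and $\E_\pi X_f=0$ for every pair $f$. For $e$ in the given class, every limit point of the law of $\zeta_e$ under $\pi$ has density proportional to $\exp(\alpha X_e+\theta X_e^2/2)$ with respect to $\lim\nu_e$. Here $\alpha\in\R$ and $|\theta|\le\omega_0$.
\end{prop}

\begin{proof}
\textbf{Step 1: Decoupling two rows.}
Let $e=\{i,j\}$ be any pair, and let $\M$ be generated by the $\zeta_f$ with $f\cap e=\emptyset$. Let $x,y\in\R^{n-2}$ be rows $i$ and $j$ of $X$ without their entries $i,j$. Let $G_r$ be the resolvent $(z_r-X^{ij}/\sqrt n)^{-1}$ of the minor without $i,j$, and put
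\[
a_r=z_r-\frac{x^TG_rx}n,\qquad b_r=z_r-\frac{y^TG_ry}n,\qquad w_r=X_e+\frac{x^TG_ry}{\sqrt n}.
\]
The Schur complement of the minor has diagonal entries $a_r,b_r$ and off-diagonal entry $-w_r/\sqrt n$. Hence $|a_r|,|b_r|\ge\im z_r$ and $|a_rb_r-w_r^2/n|\ge(\im z_r)^2$, and
\begin{equation}\label{eq:R}
R:=\Phi-\Phi^i-\Phi^j+\Phi^{ij}=n\sum_rc_r\log\Big|1-\frac{w_r^2}{na_rb_r}\Big| .
\end{equation}
Let $\pi^\tau$ agree with $\pi$ on $\M$ and have conditional density proportional to $e^{-(1-\tau)R}$ with respect to $\pi(\cdot\,|\,\M)$. Write $\E^\tau$ for its conditional expectation given $\M$. Then $\pi^1=\pi$, and all these conditional measures satisfy \eqref{eq:P}. Under $\pi^0(\cdot\,|\,\M)$, the variable $\zeta_e\sim\nu_e$ and the remaining variables of rows $i$ and $j$ form three independent families.

Put $Z=1+n^{-1/2}(\sum_{f\cap e\ne\emptyset}g_f^2)^{1/2}$. Each conditional measure has density at most $e^{Cn}$ with respect to the product of the $\nu_f$. So all moments $\E^\tau Z^l$ are bounded, uniformly in $\tau$ and in the minor. For $w=(w_r)$ we have $|\D w|\le CZ$. Applying \eqref{eq:P} to $w$ and to $|w-\E^\tau w|^2$ gives
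\begin{equation}\label{eq:w4}
\E^\tau|w-\E^\tau w|^4\le C.
\end{equation}
Differentiating \eqref{eq:R} in the entries of $X$ gives
\[
\partial R=\sum_rc_r\re\frac{-2w_r\,\partial w_r+w_r^2(\partial a_r/a_r+\partial b_r/b_r)}{a_rb_r-w_r^2/n}.
\]
We have $|w|\le C\sqrt nZ^2$ and $|\nabla a_r|+|\nabla b_r|\le CZ/\sqrt n$. Changing one $\xi_f$ changes $w$ by $O(Z)$ and each partial derivative of $a_r,b_r$ in that entry by $O(1/n)$. It follows that $|\D R|\le C(1+|w|)Z^4$. By \eqref{eq:P} and \eqref{eq:w4},
\[
\Big|\frac d{d\tau}\E^\tau w\Big|=|\Cov^\tau(w,R)|\le C(1+|\E^\tau w|).
\]
Gronwall's inequality gives $|\E^0w|\le C(1+|\E^1w|)$.

The $(i,j)$ entry of $(z_r-X/\sqrt n)^{-1}$ equals $n^{-1/2}w_r/(a_rb_r-w_r^2/n)$. The rows of this resolvent have bounded norm, so by exchangeability the entry is $O_P(n^{-1/2})$ under $\pi$. Since $|a_rb_r-w_r^2/n|\le CZ^4$, the vector $w$ is tight under $\pi$. By \eqref{eq:w4}, $\E^1w$ is tight, and therefore so is $\E^0w$. Thus $w$ and $R$ are tight under both $\pi$ and $\pi^0$.

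Let $N=\E^0e^R$. Then $\pi(|R|\le K\,|\,\M)\le e^K/N$ and $\pi^0(|R|\le K\,|\,\M)\le e^KN$ for every $K$. So $\log N$ is tight, and $\log(d\pi/d\pi^0)=R-\log N$ is tight under both measures. Hence $\pi$ and $\pi^0$ are mutually contiguous.

\smallskip\noindent\textbf{Step 2: The minor does not bias the rows.}
Let $\psi(\zeta_f)$ be either $X_f$ or a smooth bounded function with bounded derivatives. Put
\[
\Psi_i=\big(\psi(\zeta_{il})-\E_\pi\psi(\zeta_{il})\big)_{l\ne i},\qquad \mathsf m=\E_\pi[\Psi_i\,|\,\M_i],
\]
where $\M_i$ is generated by the pairs avoiding $i$. A prime denotes omission of the coordinates $i,j$. Let $m^{ij}=\E^0\Psi_i'$.

The vector $u=\mathsf m'-m^{ij}$ is $\M_i$-measurable. By \eqref{eq:P}, $\langle u,\Psi_i'-\mathsf m'\rangle=O_P(|u|)$ under $\pi$. By \eqref{eq:P} and the conditional independence of the rows, $\langle u,\Psi_i'-m^{ij}\rangle=O_P(|u|)$ under $\pi^0$, and hence under $\pi$. Subtracting gives
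\begin{equation}\label{eq:mm}
|\mathsf m'-m^{ij}|=O_P(1).
\end{equation}

Now take $j$ in the block of $i$, so that $m^{ij}=m^{ji}$. Under $\pi^0$, and hence under $\pi$, inequality \eqref{eq:P} gives
\[
\langle\Psi_i',\Psi_j'\rangle=|m^{ij}|^2+O_P(\sqrt n).
\]
Under $\pi$ the left side has variance $O(n)$, again by \eqref{eq:P}. Its mean is $O(1)$. Indeed, for each $l$ the sum of $\psi(\zeta_{i'l})$ over $i'\neq l$ in the block of $i$ has variance $O(n)$, so exchangeability gives $\Cov(\psi(\zeta_{il}),\psi(\zeta_{jl}))=O(1/n)$. Therefore $|m^{ij}|^2=O_P(\sqrt n)$. By \eqref{eq:mm}, $|\mathsf m|^2=O_P(\sqrt n)$.

This has two consequences for an arbitrary pair $e=\{i,j\}$.
\begin{itemize}
\item[(a)] Take $\psi$ bounded. By exchangeability each coordinate of $\mathsf m$ tends to $0$ in probability. Hence $\E^1\psi(\zeta_e)-\E_\pi\psi(\zeta_e)\to0$ in probability.
\item[(b)] Take $\psi=X_f$, which is centered by hypothesis. Then \eqref{eq:mm} gives $|\E^0x|+|\E^0y|=o_P(\sqrt n)$.
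\end{itemize}

\smallskip\noindent\textbf{Step 3: Identifying the limit.}
Suppose the law of $\zeta_e$ under $\pi$ converges to $\nu'$. By Steps 1 and 2, we can pass to a subsequence and choose one realization of the minor for each $n$ such that
\begin{itemize}
\item the conditional law of $\zeta_e$ under $\pi$ converges to $\nu'$;
\item $\E^0w$ and $\E^1w$ are bounded;
\item $|\E^0x|+|\E^0y|=o(\sqrt n)$.
\end{itemize}
We work conditionally on these realizations and pass to further subsequences as needed.

Under $\pi^0$, the variables $a_r,b_r$ have bounded means and variances $O(1/n)$. They therefore converge to nonzero constants $\bar a_r,\bar b_r$. Write $\bar x=x-\E^0x$ and $\bar y=y-\E^0y$. Then
\[
\frac{x^TG_ry}{\sqrt n}=\frac{\bar x^TG_r\bar y}{\sqrt n}+\frac{(\E^0x)^TG_r(\E^0y)}{\sqrt n}+o_P(1),
\]
and the middle term is bounded. Inequality \eqref{eq:P} implies \eqref{eq:P'} for $\bar x$ and $\bar y$. Apply Lemma~\ref{lem:bil} to real linear combinations of $\re G_r$ and $\im G_r$. It shows that $(x^TG_ry/\sqrt n)_r$ converges to a Gaussian vector $\Gamma$ in $\mathbb C^m\cong\R^{2m}$, independent of $\zeta_e$. By \eqref{eq:R},
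\[
R=Q(w)+o_P(1),\qquad Q(w)=-\sum_rc_r\re\frac{w_r^2}{\bar a_r\bar b_r}.
\]

The conditional density of $\pi$ with respect to $\pi^0$ is $e^R/N$. It is bounded on bounded sets of $w$, and $(\zeta_e,w)$ is tight under $\pi$. Testing against compactly supported functions shows that the limit law of $(\zeta_e,\Gamma)$ under $\pi$ is its limit law under $\pi^0$, reweighted by $\exp Q(X_e\mathbf 1+\Gamma)$ and normalized. Integrating out $\Gamma$ is a convergent Gaussian integral of the exponential of a quadratic polynomial. The result is a constant multiple of $\exp(\alpha X_e+\theta X_e^2/2)$.

\smallskip\noindent\textbf{Step 4: The size of $\theta$.}
For finite $n$, the law of $\zeta_e$ has density $e^{\ell_n(X_e)}$ with respect to $\nu_e$, where
\[
\ell_n''(x)=\E_\pi[\partial_e^2\Phi\,|\,X_e=x]+\Var_\pi(\partial_e\Phi\,|\,X_e=x)
\]
and $\partial_e=\partial/\partial X_e$. Let the relevant increments tend to zero in Lemma~\ref{lem:hess}. This gives $|\partial_e^2\Phi|\le C_0\eps$ and $|\D\partial_e\Phi|\le2C_0\eps$. By \eqref{eq:P}, $|\ell_n''|\le C_0\eps+8C_0^2\eps^2\le\omega_0$ if $\eps_0$ is small.

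Since $t>0$, the variable $X_e$ has a positive density on $\R$ under $\nu_e$. Tightness then forces $\ell_n(0)$ and $\ell_n'(0)$ to be bounded. So $\ell_n$ converges locally uniformly along a subsequence, and its limit is $\alpha x+\theta x^2/2$ plus a constant. Hence $|\theta|\le\omega_0$.
\end{proof}

\section{Proofs for inhomogeneous random graphs}\label{sec:inh}

\subsection{Proof of Theorem~\ref{thm:F}}
All the free energies in the theorem are $1$-Lipschitz in $\|V\|_\infty$. By Lemma~\ref{lem:test}, we may assume that $V$ is elementary of weight less than $\eps_0$. Fix $q$ and $s=q(1-q)$ as in Section~\ref{sec:edge}, and define
\begin{align*}
F_n(t,\lambda,\omega)&=\frac1{n^2}\log\E_0\exp\Big(\Phi(X)+\sum_e\big[\lambda_eX_e-\tfrac12\omega_e(X_e^2-s_e)\big]\Big),\\
F_n^*(t)&=\min_{\lambda}\ \min_{|\omega_e|\le\omega_0}F_n(t,\lambda,\omega).
\end{align*}
The minimum is over symmetric $k\times k$ matrices. The function $F_n$ is convex in $(\lambda,\omega)$. It differs by at most $\|V\|_\infty$ from the same function with $V=0$, which tends to infinity with $|\lambda|$, uniformly in $n$, $t$ and $\omega$. So minimizers exist and lie in a fixed compact set.

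\smallskip\noindent\textbf{Step 1: The multipliers cancel the tilt.}
Fix $t\in(0,\pi/2]$, and let $\pi$ correspond to a minimizer. We claim that
\begin{equation}\label{eq:prior}
\text{the law of $\zeta_e$ under $\pi$ converges to its law under $\PP_0$, in every edge class.}
\end{equation}
By exchangeability, the optimality conditions read
\[
\E_\pi X_e=0,\qquad(\theta-\omega_e)(\E_\pi X_e^2-s_e)\le0\quad\text{for all }|\theta|\le\omega_0 .
\]
Consider a subsequence along which $(\lambda,\omega)$ converges and the law of $\zeta_e$ converges to $\nu'$. Let $\nu$ be the law of $\zeta_e$ under $\PP_0$. Proposition~\ref{prop:edge} gives
\[
\log\frac{d\nu'}{d\nu}=\alpha'X_e+\frac12(\theta-\omega_e)X_e^2+\text{const},\qquad|\theta|\le\omega_0 .
\]
By \eqref{eq:mom}, the optimality conditions pass to the limit. Since $\nu(X_e)=0$ and $\nu(X_e^2)=s_e$,
\[
\KL(\nu'\|\nu)+\KL(\nu\|\nu')=\tfrac12(\theta-\omega_e)\big(\nu'(X_e^2)-s_e\big)\le0 .
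\]
Thus $\nu'=\nu$, which proves \eqref{eq:prior}.

\smallskip\noindent\textbf{Step 2: Interpolation.}
Differentiate $X$ with respect to $t$. By \eqref{eq:crude}, \eqref{eq:mom} and the Cauchy--Schwarz inequality, $|\partial_tF_n|\le C$ for bounded $\lambda$. So $F_n^*$ is Lipschitz, uniformly in $n$. Wherever it is differentiable, its derivative equals $\partial_tF_n$ at a minimizer.

For $0<t<\pi/2$ we compute this derivative in the variables $(\xi_e,X_e)$. Then $t$ appears only in the Gaussian density of $X_e$ given $\xi_e$, and we find
\[
\partial_tF_n=\frac1{n^2}\sum_e\E_\pi\Big[(g_e^2-1)\cot t-\frac{g_e(\xi_e-q_e)}{\sqrt{s_e}}\Big].
\]
The bracket has mean zero under $\PP_0$. By \eqref{eq:prior} and \eqref{eq:mom}, the sum tends to zero. Dominated convergence gives
\begin{equation}\label{eq:interp}
F_n^*(0)-F_n^*(\pi/2)\to0 .
\end{equation}

\smallskip\noindent\textbf{Step 3: The Gaussian endpoint.}
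Let $t=\pi/2$, and take a minimizer. By \eqref{eq:prior}, \eqref{eq:mom} and \eqref{eq:P}, the averages of $X_e$ and $X_e^2$ over each edge class converge in probability to $0$ and $s_e$. Let $\mathcal E_n$ be the event that all these averages are within $\delta_n$ of their limits. Choose $\delta_n\to0$ so slowly that $\mathcal E_n$ has probability tending to one under both $\pi$ and $\PP_0$. On $\mathcal E_n$ the multiplier terms are $o(n^2)$, so
\[
F_n^*(\pi/2)=n^{-2}\log\E_0[e^{\Phi(X)};\mathcal E_n]+o(1).
\]
Center and rescale $X$ on each edge class so that it satisfies the spherical constraints. Under $\PP_0$, the resulting matrix has the law of $X^s$ and is independent of $\mathcal E_n$. On $\mathcal E_n$ it is within $o(n)$ of $X$ in Frobenius norm. By \eqref{eq:crude},
\begin{equation}\label{eq:sph}
F_n^*(\pi/2)=\mathcal G_n(V,s)+o(1).
\end{equation}
Convergence of these quantities rests on the next lemma, proved in Appendix~\ref{app}.

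\begin{lemma}\label{lem:gauss}
Let $X$ be symmetric with zero diagonal and independent entries $X_e\sim N(0,v_e)$. Suppose that $v$ is a fixed $k\times k$ matrix with entries in $(0,1/2]$, and that $\|V''\|_\infty\le1/2$. Then $n^{-2}\log\E e^{\Phi(X)}$ converges.
\end{lemma}

For fixed $(\lambda,\omega)$, the measure $\nu_e$ makes $X_e$ Gaussian with variance $s_e/(1+\omega_es_e)\le1/2$. The matrix of means is the sum of a matrix of rank at most $k$ and a bounded diagonal matrix. By \eqref{eq:crude}, removing it changes $\Phi$ by $O(n^{3/2})$. So $F_n(\pi/2,\lambda,\omega)$ converges by Lemma~\ref{lem:gauss}. By convexity the convergence is locally uniform, and hence $F_n^*(\pi/2)$ converges. Together with \eqref{eq:sph}, this proves part (1).

\smallskip\noindent\textbf{Step 4: The Bernoulli endpoint.}
At $t=0$ we have $X_e^2-s_e=(1-2q_e)X_e$, so $\omega$ can be absorbed into $\lambda$. Removing the centering again changes $\Phi$ by $O(n^{3/2})$. Let $\PP_q$ be the law of the graph $A$ with edge probabilities $q_e$. Then \eqref{eq:interp} and \eqref{eq:sph} give
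\begin{equation}\label{eq:B}
\mathcal B_n(q):=\min_\lambda\frac1{n^2}\log\E_q\exp\Big(\Phi(A)+\sum_e\lambda_e(A_e-q_e)\Big)\longrightarrow\mathcal G\big(V,q(1-q)\big).
\end{equation}
This convergence is locally uniform in $q$. Indeed, adding $n^{-2}$ times the entropy of $\PP_q$ to $\mathcal B_n(q)$ gives an infimum of affine functions of $q$, which is concave.

Let $\pi_q$ be the tilted measure at the minimizer in \eqref{eq:B}. Its edge marginals are $q_e$, and $n^2\mathcal B_n(q)=\E_{\pi_q}\Phi-\KL(\pi_q\|\PP_q)$. For arbitrary edge probabilities $p_e$, the Gibbs variational principle gives
\begin{equation}\label{eq:gibbs}
\log\E_pe^{\Phi(A)}\ge\E_{\pi_q}\Phi-\KL(\pi_q\|\PP_p)=n^2\mathcal B_n(q)-\sum_e\KL(q_e\|p_e).
\end{equation}

Suppose first that $p$ is a fixed $k\times k$ matrix. Apply \eqref{eq:gibbs} with matrices $q$ of any size. This shows that the $\liminf$ of the free energy is at least the right side of \eqref{eq:F}.

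For the upper bound, let $q^{(n)}$ be the $k\times k$ matrix of edge marginals of the measure proportional to $e^\Phi\PP_p$. This measure is $\pi_{q^{(n)}}$, so equality holds in \eqref{eq:gibbs}. Let $\Delta_e\Phi$ be the change of $\Phi$ on adding $e$. The conditional odds of $e$ under this measure are $e^{\Delta_e\Phi}p_e/(1-p_e)$. Taylor expansion gives
\begin{equation}\label{eq:grad}
\sum_e(\Delta_e\Phi)^2\le C_0\,n^2\big(\|V'\|_\infty^2+\|V''\|_\infty^2\big).
\end{equation}
By exchangeability, $\Delta_e\Phi$ is bounded in $L^2$. So the entries of $q^{(n)}$ stay away from $0$ and $1$, and \eqref{eq:B} gives the matching upper bound with $q$ of size $k$.

Finally we pass to general $W$. For probabilities in $[c,1-c]$, the finite-$n$ free energy is $C(c)$-Lipschitz in $n^{-2}\sum_e|p_e-p_e'|$. The right side of \eqref{eq:F} is $C(c)$-Lipschitz in $\|W-W'\|_1$. Let $W'$ be a step graphon with values in $[c,1-c]$ that is close to $W$. Take a bijection that nearly attains $\delta_1(W_n,W')$, and assign each vertex to the step of $W'$ containing the image of a uniform point of its interval. The steps receive $n/k+o(n)$ vertices each with high probability, and the expected $L^1$ error is at most $\|W-W'\|_1+o(1)$. So some relabeling of the vertices gives $\|W_n-W'\|_1\le\|W-W'\|_1+o(1)$. Letting $W'\to W$ proves part (2). \qed

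\subsection{Proof of Theorem~\ref{thm:LD}}
First let $V$ and $f$ be elementary, with $V+\beta f$ of weight less than $\eps_0$. The second derivative in $\beta$ of the finite-$n$ free energy is the variance of $\tr f(A_n/\sqrt n)$ under the tilted measure. Lemmas~\ref{lem:cube} and~\ref{lem:hess} apply to this measure. By \eqref{eq:grad} for $f$, the variance is at most an absolute constant times the squared weight of $f$.

This bound on second differences survives the limit $n\to\infty$ and the uniform approximation of Lemma~\ref{lem:test}. So, for $\|V\|_*<\eps_0$ and $f\in C^6_c$, the convex function $\beta\mapsto\mathcal F_W(V+\beta f)$ is $C^1$ near $0$.

Let $\PP_V$ have density proportional to $e^{n^2\mu_n(V)}$ with respect to $\PP$. By Chernoff's bound, $\mu_n(f)$ converges in $\PP_V$-probability to the derivative at $\beta=0$, for each $f\in C^6_c$. Since $\mu_n(x^2)\le1$, it follows that $\mu_n$ converges in $\PP_V$-probability to a probability measure $\mu_{W,V}$. For any event $\mathcal A$,
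\[
\PP(\mathcal A)=\E\big[e^{n^2\mu_n(V)}\big]\ \E_V\big[e^{-n^2\mu_n(V)};\mathcal A\big].
\]
Taking $\mathcal A=\{d_{BL}(\mu_n,\mu_{W,V})<\delta\}$ proves part (1).

In part (2), the upper bound is Chernoff's inequality. For the lower bound, take $x'>x$ close to $x$ and choose $\beta'$ with $\Lambda'(\beta')=x'$. Part (1) with $V=\beta'f$ gives the lower bound $\Lambda(\beta')-\beta'x'$. Now let $x'\downarrow x$. \qed

\section{Proofs for Erd\H{o}s--R\'enyi graphs}\label{sec:ER}

\subsection{Proof of Theorem~\ref{thm:ERF}}
By Theorem~\ref{thm:F} with $k=1$, it suffices to prove that, for scalar $s$ and elementary $V$,
\begin{equation}\label{eq:G1}
\mathcal G(V,s)=\max_{\mu\in\mathcal P_s}\{\mu(V)-I_0(\mu)\}.
\end{equation}
Let $Y$ be a GOE matrix with off-diagonal variance $s/n$. For $\gamma\in\R$ and $\kappa>0$, tilt its law by
\[
\exp\Big(n\tr\Big[V(Y)+\gamma Y-\frac{\kappa-1/s}4(Y^2-s)\Big]\Big).
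\]
By the theorem of Ben Arous and Guionnet (see \cite[Section 2.6]{AGZ}), $n^{-2}$ times the logarithm of the normalizing constant converges to
\[
\psi(\gamma,\kappa)=\max_\mu\Big\{\mu(V)+\gamma\mu(x)-\frac\kappa4\big(\mu(x^2)-s\big)+\frac12\Sigma(\mu)\Big\}-\frac14\log s+\frac18 .
\]
The maximizer is unique, and its support is bounded locally uniformly in $(\gamma,\kappa)$. So $\psi$ is convex and $C^1$, with gradient $(\mu(x),(s-\mu(x^2))/4)$ evaluated at the maximizer.

Up to a bounded error, $\psi$ equals $\gamma^2/\kappa-\frac14\log\kappa+\frac14\kappa s$. It therefore has a minimizer in $\R\times(0,\infty)$. At that point the maximizing measure lies in $\mathcal P_s$, so $\min\psi$ is the right side of \eqref{eq:G1}.

Under the tilted law at the minimizer, Chernoff's bound gives $n^{-1}\tr Y\to0$ and $n^{-1}\tr Y^2\to s$ in probability. This law is orthogonally invariant. For every unit vector $u$, the conditional mean of $(u^TYu)^2$ given the spectrum is
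\[
\frac{(\tr Y)^2+2\tr Y^2}{n(n+2)}=o_P(1).
\]
So the diagonal of $\sqrt nY$ has Frobenius norm $o_P(n)$. Its off-diagonal entries have average $o_P(1)$ and average square $s+o_P(1)$. The same statements hold under the untilted law. The argument for \eqref{eq:sph} now gives $\min\psi=\mathcal G(V,s)$, which proves \eqref{eq:G1}. \qed

\subsection{Proof of Theorem~\ref{thm:ER}}
Put $s=q(1-q)$ and $\delta=\delta_p$. Here constants depend only on $p$.

\smallskip\noindent\textbf{Step 1: Choosing the test function.}
On $(-2,2)$,
\[
2\,\mathrm{p.v.}\!\int\frac{(1+\varphi(y))\,d\sigma(y)}{x-y}=x(1+\varphi(x))-2\int\frac{\varphi(x)-\varphi(y)}{x-y}\,d\sigma(y).
\]
The affine map in the statement has slope $\sqrt s+O(\delta)$ and intercept $O(\delta)$. Hence, on the support of $\mu$,
\[
2\,\mathrm{p.v.}\!\int\frac{d\mu(y)}{x-y}=\frac xs+2\phi'(x)\qquad\text{with }\|\phi\|_{C^6}\le C\delta .
\]
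For Lipschitz $T$ it follows that
\begin{equation}\label{eq:SD}
\iint\frac{T(x)-T(y)}{x-y}\,d\mu(x)d\mu(y)=\int\Big(\frac xs+2\phi'\Big)T\,d\mu .
\end{equation}
Taking $T=x$ gives $\int x\phi'\,d\mu=0$. By Fatou's lemma, \eqref{eq:SD} holds with ``$\le$'' for every increasing $T\in L^2(\mu)$.

Define $\theta$ by
\[
\log\frac{q(1-p)}{p(1-q)}=\frac\theta2(1-2q),
\]
with $\theta=0$ if $p=1/2$. Then $|\theta|\le C\delta$. Let $V=\theta x^2/4-\phi$ on the support of $\mu$. Extend it to a function supported in $[-3,3]$ with $\|V\|_{C^6}\le C\delta$. For small $\delta$, Lemma~\ref{lem:test} gives $\|V\|_*<\eps_0$.

\smallskip\noindent\textbf{Step 2: The pair $(q,\mu)$ is a global maximizer in \eqref{eq:ERF}.}
Let $q'\in(0,1)$ and $s'=q'(1-q')$, and let $\mu'\in\mathcal P_{s'}$ have $I_0(\mu')<\infty$. Let $T$ be the increasing map that pushes $\mu$ to $\mu'$. Put
\[
\varrho=\sqrt{s'/s},\qquad\widetilde T=T/\varrho,\qquad D=\|\widetilde T-x\|_{L^2(\mu)} .
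\]
Since $\int\widetilde T^2d\mu=s$, we have $\int x(\widetilde T-x)\,d\mu=-D^2/2$. Scale invariance of $I_0$, the inequality $\log u\le u-1$, and \eqref{eq:SD} give
\[
I_0(\mu')-I_0(\mu)=-\frac12\iint\log\frac{\widetilde T(x)-\widetilde T(y)}{x-y}\,d\mu\,d\mu\ge\frac{D^2}{4s}-\int\phi'\,(\widetilde T-x)\,d\mu .
\]
Next, expand $V$ to first order, and use $\int x\phi'\,d\mu=0$ and $2\int x(T-x)\,d\mu=s'-s-\|T-x\|^2_{L^2(\mu)}$. This gives
\[
\mu'(V)-\mu(V)\le\frac\theta4(s'-s)-\varrho\int\phi'\,(\widetilde T-x)\,d\mu+C\delta\|T-x\|_{L^2(\mu)}^2 .
\]
We have $|\varrho-1|\le C|q'-q|$ and $\|T-x\|_{L^2(\mu)}\le C(D+|q'-q|)$. Finally, the choice of $\theta$ and Pinsker's inequality give
\begin{align*}
\tfrac12\KL(q'\|p)-\tfrac12\KL(q\|p)&=\tfrac12\KL(q'\|q)+\tfrac\theta4\big(s'-s+(q'-q)^2\big)\\
&\ge\tfrac\theta4(s'-s)+(1-C\delta)(q'-q)^2 .
\end{align*}
Combining these bounds, the value in \eqref{eq:ERF} at $(q',\mu')$ minus the value at $(q,\mu)$ is at most
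\[
-\frac{D^2}{4s}-(q'-q)^2+C\delta\big(D^2+(q'-q)^2\big).
\]
This is nonpositive for small $\delta$.

\smallskip\noindent\textbf{Step 3: Conclusion.}
By Step 2, $\mathcal F_p(V)=\mu(V)-I_0(\mu)-\frac12\KL(q\|p)$. By \eqref{eq:ERF}, $\mathcal F_p(V+\beta f)\ge\mathcal F_p(V)+\beta\mu(f)$ for $f\in C_c^6$ and small $\beta$ of either sign. Differentiability gives $\mu_{p,V}=\mu$. Theorem~\ref{thm:LD}(1) completes the proof. \qed

\appendix
\section{Proofs of auxiliary lemmas}\label{app}

\subsection{Proof of Lemma~\ref{lem:cube}}
Let $p_\alpha$ be the conditional probability that $x_\alpha=1$ given the other coordinates, and put $v_\alpha=p_\alpha(1-p_\alpha)$. The operators $Q_\alpha f=(x_\alpha-p_\alpha)\partial_\alpha f$ are orthogonal projections. The operator $\mathcal L=\sum_\alpha Q_\alpha$ has the constants as its kernel, and
\[
\langle f,\mathcal Lf\rangle=\sum_\alpha\E\big[v_\alpha(\partial_\alpha f)^2\big].
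\]
Since $v_\alpha\le1/4$, it suffices to prove $\|\mathcal Lf\|^2\ge\frac12\langle f,\mathcal Lf\rangle$, which gives a spectral gap of at least $1/2$.

Fix $\alpha\ne\beta$ and condition on the other coordinates. Let $\pi_{ab}$ be the law of $(x_\alpha,x_\beta)$, with marginals $r_a$ and $c_b$. Put
\[
J=J_{\alpha\beta}=\log\frac{\pi_{00}\pi_{11}}{\pi_{01}\pi_{10}},\qquad\bar k=r_0r_1c_0c_1,\qquad\delta=\pi_{00}\pi_{11}-\pi_{01}\pi_{10}.
\]
Then $\pi_{ab}=r_ac_b+(-1)^{a+b}\delta$. Up to factors $1+O(J)$ that are uniform in the marginals, we have $\pi_{ab}=r_ac_b$, $\delta=\bar kJ$, and $v_\alpha v_\beta=\bar k$ at each of the four points.

Let $\Pi=\prod_{a,b}\pi_{ab}$ and $\kappa=\Pi/\bar k$, and write $\bar a=1-a$. At the point $(a,b)$,
\begin{align*}
\pi_{ab}(x_\alpha-p_\alpha)(x_\beta-p_\beta)&=\frac{(-1)^{a+b}\,\Pi}{\pi_{\bar a\bar b}\,r_ac_b}=(-1)^{a+b}\kappa-\frac{\kappa\delta}{\pi_{\bar a\bar b}}\\
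&=(-1)^{a+b}\kappa-\pi_{ab}v_\alpha v_\beta\big(J+O(J^2)\big).
\end{align*}
Multiply by $\partial_\alpha f\,\partial_\beta f$ and sum over $(a,b)$. The first term yields $\kappa(\partial_\alpha\partial_\beta f)^2\ge0$. Put $u_\alpha=v_\alpha\partial_\alpha f$. Since $\sum_\beta J_{\alpha\beta}^2\le\eps_1^2$,
\[
\sum_{\alpha\ne\beta}\langle Q_\alpha f,Q_\beta f\rangle\ge-\E\Big[u^TJu+C\sum_{\alpha,\beta}J_{\alpha\beta}^2|u_\alpha u_\beta|\Big]\ge-(\eps_1+C\eps_1^2)\langle f,\mathcal Lf\rangle .
\]
The diagonal terms of $\|\mathcal Lf\|^2$ sum to $\langle f,\mathcal Lf\rangle$. The claim follows for small $\eps_1$. \qed

\subsection{Proof of Lemma~\ref{lem:hess}}
By linearity it suffices to treat $V=\log|z-\cdot|$, with the bound $C_0(1+\eta^{-4})[u][v]$, where $\eta=\im z$. Put
\[
G=(z-X/\sqrt n)^{-1},\qquad\Delta_\alpha=Y_\alpha/\sqrt n,\qquad T_\alpha=\Delta_\alpha(1-G\Delta_\alpha)^{-1}.
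\]
The matrix $T_\alpha$ is supported on $e_\alpha\times e_\alpha$. For large $n$, its off-diagonal entries are $O(|h_\alpha|/\sqrt n)$ and its diagonal entries are $O(|h_\alpha|/(n\eta))$. The identity
\[
1-G\Delta_\alpha-G\Delta_\beta=(1-G\Delta_\alpha)(1-G\Delta_\beta)-G\Delta_\alpha G\Delta_\beta
\]
gives
\[
J_{\alpha\beta}=n\log|\det(1-GT_\alpha GT_\beta)|=-n\re\tr(GT_\alpha GT_\beta)+O\Big(\frac{|h_\alpha h_\beta|}n\|G_{e_\alpha e_\beta}\|^4\Big),
\]
where $G_{ef}$ is the $2\times2$ submatrix with rows $e$ and columns $f$.

By the Cauchy--Schwarz inequality on the diagonal entries, $\|\sum_\alpha u_\alpha T_\alpha\|_F\le C_0n^{-1/2}(1+\eta^{-1})[u]$. So the trace terms contribute at most $C_0\eta^{-2}(1+\eta^{-1})^2[u][v]$. For each $e$,
\[
\sum_f\|G_{ef}\|^4\le\eta^{-2}\sum_f\|G_{ef}\|_F^2\le2n\eta^{-4}.
\]
By the Schur test, the error terms contribute at most $C_0\eta^{-4}[u][v]$. \qed

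\subsection{Proof of Lemma~\ref{lem:bil}}
Inequality \eqref{eq:P'} gives $\E\langle u,x\rangle^4\le C|u|^4$ and $\Var(x^TBx)\le C\|B\|_F^2$, and likewise for $y$. Let $\tilde x=M^Tx$ have covariance $S$ and characteristic function $\varphi$. Then $\|S\|\le C$, and the first three derivatives of $\varphi$ are bounded as multilinear forms. Moreover,
\[
\nabla^2\varphi(v)+\varphi(v)S=-\E\big[(\tilde x\tilde x^T-S)e^{i\langle\tilde x,v\rangle}\big].
\]
By duality with the variance bound for quadratic forms, this matrix has Frobenius norm at most $C$.

Put $\mathbf v(v)=\nabla\varphi(v)+\varphi(v)Sv$. Its Jacobian is $\nabla^2\varphi+\varphi S+Sv\,\nabla\varphi^T$. This matrix has Frobenius norm at most $C(1+|v|)$, and it is locally Lipschitz in operator norm with constant $C(1+|v|)$. Apply \eqref{eq:P'} to $y\mapsto\mathbf v(\tau y/\sqrt n)$ with $\tau\in[0,1]$. This gives $\E|\mathbf v-\E\mathbf v|^2\le C/n$. Since $y$ is centered and $\E|y|^2\le Cn$, we get $|\E\langle y,\mathbf v\rangle|\le C$.

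Let $\chi(\tau)=\E e^{i\tau Y}=\E\varphi(\tau y/\sqrt n)$. Then
\[
\chi'(\tau)=\frac{\E\langle y,\mathbf v\rangle}{\sqrt n}-\tau\,\E\Big[\varphi(\tau y/\sqrt n)\,\frac{y^TSy}n\Big]=-\tau\Var(Y)\,\chi(\tau)+O(n^{-1/2}),
\]
because $y^TSy/n$ has mean $\Var Y$ and variance $O(1/n)$. Solving this differential equation proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:gauss}}
It suffices to show, for each $\beta\in[0,1]$, that the mean of $n^{-1}\tr V(X/\sqrt n)$ converges under the measure tilted by $e^{\beta\Phi}$. We then integrate over $\beta$.

Write $X_e=\sqrt{v_e}\,g_e$. The tilted measure is proportional to $e^{-U(g)}$, where $U=|g|^2/2-\beta\Phi$ has Hessian between $1/2$ and $3/2$. Consider the Euler scheme
\[
g^{l+1}=g^l-h\nabla U(g^l)+\sqrt{2h}\,Z^l,\qquad g^0=0,
\]
with independent standard Gaussian vectors $Z^l$. For a potential on $\R^N$ with these Hessian bounds and for $h\le1$, \cite[Theorem 1]{Dal} states that the $W_2$ distance from the law of $g^l$ to the target is at most $(1-h/2)^l$ times the initial distance, plus $C\sqrt{hN}$. Here this is at most $Cn((1-h/2)^l+\sqrt h)$. Our observable is $(C/n)$-Lipschitz in $g$. So it suffices to prove convergence of its mean at $g^l$, for fixed $h$ and $l$.

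View $g^l/\sqrt n$ as a symmetric matrix, and use the norm $(n^{-1}\E\|\cdot\|_F^2)^{1/2}$. We claim that, as $n\to\infty$, this matrix can be approximated to any accuracy by a fixed noncommutative polynomial in independent GOE matrices and the $k$ block projections. Such polynomials have convergent normalized traces and operator norms with bounded moments and a bounded limit superior \cite[Chapter 5]{AGZ}. So the claim implies the lemma.

We prove the claim by induction on $l$. One step of the scheme is composed of four operations, each Lipschitz in the above norm.
\begin{itemize}
\item Linear combinations, including the addition of a new GOE matrix, preserve polynomials.
\item Entrywise multiplication by a block-constant matrix is a linear combination of left and right multiplications by block projections.
\item Applying $V'$ to a polynomial is approximated by applying a polynomial, by the Weierstrass theorem and the bound on operator norms.
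\item Deleting the diagonal of a polynomial subtracts, up to $o(1)$, a fixed linear combination of block projections. This follows from invariance under block-orthogonal conjugation and the convergence in $L^2$ of normalized block traces.
\end{itemize}
This completes the induction. \qed

\begin{thebibliography}{99}\small
\bibitem{AJKPV} N.~Anari, V.~Jain, F.~Koehler, H.~T.~Pham and T.-D.~Vuong. Universality of spectral independence with applications to fast mixing in spin glasses. \emph{Proc. SODA}, 2024.
\bibitem{AGZ} G.~W.~Anderson, A.~Guionnet and O.~Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.
\bibitem{Aug} F.~Augeri. Large deviations of the empirical spectral measure of supercritical sparse Wigner matrices. \emph{Adv. Math.}, 2025.
\bibitem{BAG} G.~Ben Arous and A.~Guionnet. Large deviations for Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory Related Fields} 108, 1997.
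\bibitem{BS} B.~B.~Bhattacharya and S.~Sen. High temperature asymptotics of orthogonal mean-field spin glasses. \emph{J. Stat. Phys.} 162, 2016.
\bibitem{BC1} C.~Bordenave and P.~Caputo. A large deviation principle for Wigner matrices without Gaussian tails. \emph{Ann. Probab.} 42, 2014.
\bibitem{BC2} C.~Bordenave and P.~Caputo. Large deviations of empirical neighborhood distribution in sparse random graphs. \emph{Probab. Theory Related Fields} 163, 2015.
\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232, 2006.
\bibitem{CV} S.~Chatterjee and S.~R.~S.~Varadhan. The large deviation principle for the Erd\H{o}s--R\'enyi random graph. \emph{European J. Combin.} 32, 2011.
\bibitem{CKPR} L.~F.~Cugliandolo, J.~Kurchan, G.~Parisi and F.~Ritort. Matrix models as solvable glass models. \emph{Phys. Rev. Lett.} 74, 1995.
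\bibitem{Dal} A.~S.~Dalalyan. Further and stronger analogy between sampling and optimization: Langevin Monte Carlo and gradient descent. \emph{Proc. COLT}, 2017.
\bibitem{Gui02} A.~Guionnet. Large deviations upper bounds and central limit theorems for non-commutative functionals of Gaussian large random matrices. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38, 2002.
\bibitem{Gui22} A.~Guionnet. Rare events in random matrix theory. \emph{Proc. ICM}, 2022.
\bibitem{GH} A.~Guionnet and J.~Husson. Large deviations for the largest eigenvalue of Rademacher matrices. \emph{Ann. Probab.} 48, 2020.
\bibitem{GS} A.~Guionnet and D.~Shlyakhtenko. Free diffusions and matrix models with strictly convex interaction. \emph{Geom. Funct. Anal.} 18, 2009.
\bibitem{GZ} A.~Guionnet and O.~Zeitouni. Concentration of the spectral measure for large matrices. \emph{Electron. Commun. Probab.} 5, 2000.
\bibitem{JLV} H.~Jiang, Y.~T.~Lee and S.~S.~Vempala. A generalized central limit conjecture for convex bodies. \emph{Geometric Aspects of Functional Analysis}, Springer, 2020.
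\bibitem{LP} M.~Ledoux and I.~Popescu. Mass transportation proofs of free functional inequalities, and free Poincar\'e inequalities. \emph{J. Funct. Anal.} 257, 2009.
\bibitem{MPR} E.~Marinari, G.~Parisi and F.~Ritort. Replica field theory for deterministic models II: a non-random spin glass with glassy behaviour. \emph{J. Phys. A} 27, 1994.
\bibitem{Voi} D.~Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, I. \emph{Comm. Math. Phys.} 155, 1993.
\bibitem{ZZ} X.~Zhu and Y.~Zhu. Central limit theorems for linear spectral statistics of inhomogeneous random graphs with graphon limits. arXiv:2412.19352.
\bibitem{Zhu} Y.~Zhu. A graphon approach to limiting spectral distributions of Wigner-type matrices. \emph{Random Structures Algorithms} 56, 2020.
\end{thebibliography}

\end{document}
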